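\documentclass[12pt, oneside]{amsart}

\usepackage[T1]{fontenc}
\usepackage{palatino}
\usepackage{amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\GM}{\mathbf{G}_{m}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Db}{\overline{\mathcal{D}}}
\newcommand{\Pb}{\overline{\mathcal{P}}}
\newcommand{\VD}{\mathbb{D}}
\newcommand{\pH}{{}^{p}\!H}
\newcommand{\Perv}{\operatorname{Perv}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\iHom}{\underline{\operatorname{Hom}}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\eu}{\operatorname{eu}}
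\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}

\title[Almost connected Tannaka groups]{Almost Connected Tannaka Groups in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the component group of the Tannaka group of any $\ell$-adic perverse sheaf on a semiabelian variety, in any characteristic. It is dual to the group of torsion points whose skyscrapers are generated by the sheaf under convolution. We also show that a simple perverse sheaf of Euler characteristic one lives on a coset of the maximal torus. Heuristically, twisting by characters deforms every sheaf that is not punctual, whereas a tensor functor out of the representations of a finite group cannot be deformed. As an application, the Tannaka group of a simple perverse sheaf supported on a Sidon set always contains the special linear group.
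\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Convolution attaches an algebraic group $G(M)$ to a perverse sheaf $M$ on a semiabelian variety. In this paper we compute its group of components, and describe its characters. Throughout, $k$ is an algebraically closed field, $\ell$ is a prime invertible in $k$, and sheaves have coefficients in $\Lambda:=\overline{\mathbf{Q}}_{\ell}$.\footnote{Our main interest is in positive characteristic, but the proofs are the same for all $k$. See \ref{ssec:earlier} for what was known in each case.}

\subsection{Convolution and Tannaka groups}

Let $X$ be a semiabelian variety over $k$, that is, an extension
\[ 0\longrightarrow T\xrightarrow{\ i\ } X\xrightarrow{\ \pi\ } A\longrightarrow 0 \]
of an abelian variety by a torus. A perverse sheaf on $X$ is \emph{negligible} if its Euler characteristic vanishes. Modulo negligible objects, perverse sheaves form a Tannakian category $\Pb(X)$ under convolution. The subcategory $\langle M\rangle$ generated by one object is the category of representations of its \emph{Tannaka group}:
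\[ \langle M\rangle\simeq\Rep G(M). \]
Over a finite field, this group and its arithmetic variant govern the distribution of the exponential sums
\[ \sum_{x\in X(\mathbf{F}_{q})}\operatorname{tr}(\mathrm{Frob}_{x}\mid M)\,\chi(x) \]
as the character $\chi$ varies; see \cite{Ka12,FFK,Zu}.

The skyscraper sheaves satisfy $\delta_{x}*\delta_{y}\simeq\delta_{x+y}$. Each one that lies in $\langle M\rangle$ is therefore a character of $G(M)$, and torsion points give characters of finite order. The problem of \emph{almost connectedness} asks whether these account for all the finite quotients of $G(M)$.

Over the complex numbers the answer is yes, by theorems of Weissauer and Podelski. In characteristic $p$ it was known, to our knowledge, only for sheaves defined over a finite field, and then only on $\GM$ and on abelian varieties. In particular it was open on $\GM^{2}$.

\subsection{Twisting as a deformation}

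Here is the idea of our approach. A quotient $H$ of $G(M)$ gives a tensor functor
\[ \Rep H\longrightarrow\Pb(X). \]
Tensoring with a character sheaf of $X$ respects convolution, so this functor moves in a family indexed by the characters. One expects its first order deformations to be measured by a cohomology group with coefficients in the Lie algebra of $H$. If $H$ is finite, the family should thus be constant to first order. On the other hand, a subvariety of positive dimension always carries a nontrivial part of $H^{1}(X)$, and a sheaf supported on it must move.

To make this precise we only need the derivative of the family. For a class $u\in H^{1}(X,\Lambda)$ it is the cup product
\[ \theta_{u}(K):K\longrightarrow K[1], \]
which is a derivation for convolution. The first theorem below then comes down to the fact that an \'etale algebra has no derivations. The second is obtained by differentiating twice.

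\subsection{Components and characters}

\subsubsection{The component group}

For a perverse sheaf $M$ on $X$, put
\[ \Gamma(M):=\{x\in X(k)_{\mathrm{tors}} : \delta_{x}\in\langle M\rangle\}. \]
Our main result, Theorem~\ref{main}, says that this group is finite and that
\[ G(M)/G(M)^{\circ}\simeq\Hom(\Gamma(M),\Lambda^{\times}). \]
There is no hypothesis on the ramification of $M$, and $M$ need not be semisimple or of arithmetic origin. It follows that a simple non-negligible perverse sheaf has finite Tannaka group exactly when it is the skyscraper at a torsion point.

\subsubsection{The characters}

Characters of $G(M)$ are objects of Euler characteristic one. Theorem~\ref{rankone} says that a simple perverse sheaf of Euler characteristic one is a translate of a sheaf on $T$. The same holds for every simple non-negligible $M$ such that $G(M)^{\circ}$ is solvable. This reduces the classification of invertible objects to the case of a torus, where Gabber and Loeser showed that they are hypergeometric \cite[\S 8]{GL}.

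\subsubsection{Example: tori}

Let $X=\GM^{d}$ in characteristic $p$. The finite groups that occur as $G(M)/G(M)^{\circ}$ are precisely the abelian groups of order prime to $p$ that are generated by $d$ elements. Wild ramification therefore contributes no components.

\subsubsection{Example: abelian varieties}

Let $X=A$. Then $T$ is trivial, so a simple non-negligible perverse sheaf is either a skyscraper or has a Tannaka group with non-solvable identity component.

\subsubsection{Example: the additive group}

The restriction to semiabelian varieties is necessary. In characteristic $p$ the Fourier transform turns convolution on $\mathbf{G}_{a}$ into tensor product. Tannaka groups become monodromy groups of local systems on open subsets of the line, and these can be finite and nonabelian. Our argument has nothing to work with here, as $H^{1}(\mathbf{G}_{a},\Lambda)=0$.

\subsection{Big monodromy}

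A common way to compute a Tannaka group is Larsen's alternative \cite{Ka04}: if $G\subset GL(V)$ acts irreducibly on $\mathfrak{sl}(V)$, then either $G$ contains $SL(V)$ or $G$ is finite modulo scalars. The second case has to be excluded by other means. One option is to compute an eighth moment and apply a theorem of Guralnick and Tiep \cite{GT}, which rests on the classification of finite simple groups.

On a semiabelian variety the second case never occurs when $\dim V\geq2$ (Corollary~\ref{larsen}). We deduce that $G(M)$ contains the special linear group whenever $M$ is simple and its support is a Sidon set (Theorem~\ref{sidon}). The use of Sidon sets to verify Larsen's hypothesis is due to Forey, Fres\'an and Kowalski \cite{FFK,FFK2}; our contribution is the removal of the alternative.

\subsection{Earlier work on almost connectedness}\label{ssec:earlier}

The category $\Pb(X)$ was constructed by Gabber and Loeser \cite{GL} for tori. It was constructed by Kr\"amer and Weissauer \cite{KW} for complex abelian varieties, and by Kr\"amer \cite{Kr14} for complex semiabelian varieties. Over finite fields, Forey, Fres\'an and Kowalski \cite{FFK} treat all connected commutative groups.

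Almost connectedness for complex abelian varieties is a theorem of Weissauer \cite{We12}. It is closely tied to the fact that, on such a variety, simple perverse sheaves of Euler characteristic one are skyscrapers \cite{KW}. Kr\"amer \cite{Kr22} extended the theorem to holonomic $\mathcal{D}$-modules using the Fourier--Mukai transform. Recently Podelski \cite{Po} proved it for holonomic $\mathcal{D}$-modules on complex semiabelian varieties. Thus Theorem~\ref{main} is not new in characteristic zero.

In positive characteristic, Katz \cite[Ch.~8]{Ka12} settled the case of pure sheaves on $\GM$ over a finite field. For abelian varieties over a finite field, Forey, Fres\'an and Kowalski \cite[Ch.~8]{FFK} showed that a pure sheaf whose arithmetic Tannaka group is finite modulo scalars is punctual. Their theorem does not cover tori. Our results apply to all semiabelian varieties, all ground fields and all perverse sheaves.

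The construction of $\Pb(X)$ requires a generic vanishing theorem. For abelian varieties in characteristic $p$, the versions in \cite{We16,EK,FFK} assume that the sheaf is of arithmetic origin. We need one without this assumption, and in Section~\ref{sec:gv} we derive it from the Betti number estimates of Sawin, Forey, Fres\'an and Kowalski \cite{SFFK}. Section~\ref{sec:cat} adapts the constructions of \cite{GL,KW,Kr14}. The main arguments are in Section~\ref{sec:twist}.

\section{Generic vanishing}\label{sec:gv}

\subsection{Recollections on perverse sheaves}

For a variety $Y$ over $k$ we write $\DD(Y):=D^{b}_{c}(Y,\Lambda)$, with perverse heart $\Perv(Y)$ and Verdier duality $\VD$. All functors are derived, and Tate twists are omitted. The Euler characteristic is
\[ \eu(K):=\sum_{j}(-1)^{j}\dim H^{j}_{c}(Y,K). \]
We use \cite{BBD} freely. In particular, for $f$ affine, $f_{!}$ is left $t$-exact and $f_{*}$ is right $t$-exact (Artin's theorem). For the constructibility of nearby cycles, and the K\"unneth formula for $f_{*}$ over a field, see \cite{De77}.

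The \emph{complexity} $c(K)$ of $K\in\DD(\PP^{N})$ is the maximum, over $0\leq m\leq N$, of the total dimension of the cohomology of $K$ on a geometric generic linear subspace of dimension $m$. Taking $m=N$ shows that $c(K)$ bounds the sum of the Betti numbers of $K$.

\begin{theorem}[{\cite[\S 5]{SFFK}}]\label{qst}
There is a constant $b_{N}$ such that
\[ c(K\otimes K')\leq b_{N}\,c(K)\,c(K') \]
for all $K,K'\in\DD(\PP^{N})$.
\end{theorem}

\subsection{Characters}

From now on $X$ is a semiabelian variety, and $T$, $A$, $i$, $\pi$ are as in the introduction. We write $m$ for the group law. The Tate module
\[ \Pi_{X}:=\varprojlim_{a}X[\ell^{a}] \]
is a finite free $\ZZ_{\ell}$-module, and is exact as a functor of $X$. The \'etale coverings $[\ell^{a}]$ exhibit it as a quotient of $\pi_{1}(X,0)$.

Let $\widehat{X}$ be the group of characters $\Pi_{X}\to\Lambda^{\times}$ of finite order. Each $\chi\in\widehat{X}$ gives a local system $L_{\chi}$ of rank one, trivialized at the origin, with
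\[ m^{*}L_{\chi}\simeq L_{\chi}\boxtimes L_{\chi}. \]
We set $K_{\chi}:=K\otimes L_{\chi}$.

\begin{lemma}\label{euler}
We have $\eu(K_{\chi})=\eu(K)$ for all $K\in\DD(X)$ and $\chi\in\widehat{X}$.
\end{lemma}

\begin{proof}
The Euler characteristic can be computed on the derived reduction of an integral model. Since $\chi$ has $\ell$-power order, the reduction of $L_{\chi}$ is trivial.
\end{proof}

\subsection{Good characters}

\begin{definition}
A character $\chi\in\widehat{X}$ is \emph{good} for a perverse sheaf $M$ if $\pi_{!}M_{\chi}\to\pi_{*}M_{\chi}$ is invertible and $H^{j}_{c}(X,M_{\chi})=0$ for $j\neq0$. It is good for a complex $K$ if it is good for every $\pH^{j}K$.
\end{definition}

\begin{theorem}\label{gv}
Every $K\in\DD(X)$ admits a good character.
\end{theorem}

A character is good for a direct sum if and only if it is good for each summand. Hence finitely many complexes always have a good character in common.

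\begin{corollary}\label{dims}
Let $\chi$ be good for $K$. Then $\pi_{!}K_{\chi}\to\pi_{*}K_{\chi}$ is invertible, and
\[ H^{j}_{c}(X,K_{\chi})\simeq H^{j}(X,K_{\chi}) \]
has dimension $\eu(\pH^{j}K)$. In particular $\eu(M)\geq0$ for every perverse sheaf $M$.
\end{corollary}

\begin{proof}
For perverse $K$, use Lemma~\ref{euler} and the properness of $A$. The general case follows by induction along the perverse truncations. The last claim uses Theorem~\ref{gv}.
\end{proof}

\subsubsection{Proof of Theorem~\ref{gv}}

We may assume that $K=M$ is perverse. Suppose that $\pi_{!}M_{\chi}\to\pi_{*}M_{\chi}$ is invertible. By the projection formula, this remains true when $\chi$ is multiplied by a character of $\Pi_{A}$. Moreover $\pi$ is affine, so $\pi_{*}M_{\chi}$ is perverse on $A$. The theorem therefore follows from the next two lemmas, the first of which goes back to \cite{GL}.

\begin{lemma}
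For every $K\in\DD(X)$ there is a $\chi\in\widehat{X}$ such that $\pi_{!}K_{\chi}\to\pi_{*}K_{\chi}$ is invertible.
\end{lemma}

\begin{proof}
We use induction on $\dim T$, the case $T=0$ being trivial. Choose a subtorus $\GM\subset T$ and let $q:X\to X':=X/\GM$. It is enough to find $\chi$ with $q_{!}K_{\chi}\simeq q_{*}K_{\chi}$. Indeed, induction then provides $\chi'\in\widehat{X'}$ for this complex on $X'$, and $\chi\chi'$ works for $K$.

Cover $X'$ by finitely many opens $U$ over which $q$ has a section. On $q^{-1}U\simeq\GM\times U$, the sheaf $L_{\chi}$ is the external product of $L_{\psi}$, where $\psi:=\chi|_{\Pi_{\GM}}$, with a local system on $U$. The map $\chi\mapsto\psi$ has infinite image. So it suffices to show that, for all but finitely many $\psi$, the direct image of $K\otimes L_{\psi}$ on $\PP^{1}\times U$ vanishes along $\{0,\infty\}\times U$.

Its stalk at $(0,y)$ is
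\[ R\Gamma\big(I,(\Psi K)_{y}\otimes\psi\big), \]
where $\Psi K$ is the complex of nearby cycles and $I$ is the inertia group at $0$. This vanishes unless $\psi^{-1}|_{I}$ is a subquotient of the cohomology of $(\Psi K)_{y}$. As $\Psi K$ is constructible, only finitely many characters of $I$ occur in this way as $y$ varies. Since $I$ surjects onto $\Pi_{\GM}$, only finitely many $\psi$ are excluded. The same argument applies at $\infty$.
\end{proof}

\begin{lemma}
Let $M$ be perverse on an abelian variety $A$ of dimension $g\geq1$, and let $n$ run through the powers of $\ell$. Among the $n^{2g}$ characters with $\chi^{n}=1$, only $O(n^{2g-2})$ satisfy $H^{j}(A,M_{\chi})\neq0$ for some $j\neq0$.
\end{lemma}

\begin{proof}
By duality it is enough to treat $j<0$. Embed $A\subset\PP^{N}$ by a symmetric very ample line bundle of class $h$, and fix a smooth hyperplane section $Y\subset A$. Let $f_{n}:Y\to\PP^{N}$ be the restriction of $[n]$. It is finite and unramified.

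The sheaf $[n]^{*}M$ is perverse and $A\setminus Y$ is affine. By Artin's theorem, restriction to $Y$ gives for $j<0$ an injection
\[ \bigoplus_{\chi^{n}=1}H^{j}(A,M_{\chi})\simeq H^{j}(A,[n]^{*}M)\hookrightarrow H^{j}(\PP^{N},M\otimes f_{n*}\Lambda). \]
In view of Theorem~\ref{qst}, it remains to show that $c(f_{n*}\Lambda)=O(n^{2g-2})$.

Let $Y_{r}$ be the preimage under $f_{n}$ of a geometric generic linear subspace of codimension $r$. We have to bound the sum of its Betti numbers. By Bertini's theorem for unramified morphisms \cite[Thm.~6.3]{Jo}, $Y_{r}$ is empty for $r\geq g$, and is otherwise obtained from $Y$ by cutting successively with $r$ smooth ample divisors of class $n^{2}h$. Weak Lefschetz and Poincar\'e duality bound its Betti numbers outside the middle degree by those of $Y$. The middle one is then controlled by the Euler characteristic
\[ \int_{Y}c(T_{Y})\,(n^{2}h)^{r}\,(1+n^{2}h)^{-r}, \]
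where $c(T_{Y})$ is the total Chern class. This is a polynomial in $n^{2}$ of degree at most $\dim Y=g-1$.
\end{proof}

\section{The tensor category $\Pb(X)$}\label{sec:cat}

\subsection{Negligible complexes}

The convolution product
\[ K*K':=m_{!}(K\boxtimes K') \]
makes $\DD(X)$ symmetric monoidal, with unit $\delta_{0}$. By the K\"unneth formula, each functor $K\mapsto H^{*}_{c}(X,K_{\chi})$ is symmetric monoidal.

\begin{definition}
A complex $K\in\DD(X)$ is \emph{negligible} if $\eu(\pH^{j}K)=0$ for all $j$. We denote by $\Db(X)$ the Verdier quotient of $\DD(X)$ by the negligible complexes.
\end{definition}

The function $\eu$ is additive and nonnegative on $\Perv(X)$, so the negligible perverse sheaves form a Serre subcategory. In this situation the perverse $t$-structure descends to $\Db(X)$, and its heart $\Pb(X)$ is the Serre quotient of $\Perv(X)$; see \cite[Prop.~3.6.1]{GL}. The simple objects of $\Pb(X)$ are the simple non-negligible perverse sheaves.

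\subsubsection{Minimal representatives}\label{sssec:minimal}

Call a perverse sheaf \emph{minimal} if it has no nonzero negligible subobject or quotient. An extension of minimal sheaves is minimal. By the definition of a Serre quotient, morphisms between minimal sheaves are the same in $\Perv(X)$ and in $\Pb(X)$.

Every object of $\Pb(X)$ has a minimal representative, which is then unique up to isomorphism. To obtain it, pass to the smallest subobject with negligible quotient, and divide that by its largest negligible subobject.

\subsubsection{The fibre functor}

By Theorem~\ref{gv}, there is an ultrafilter $\mathcal{U}$ on $\widehat{X}$ that contains the set of good characters of every complex. The ultraproducts
\[ \omega^{j}(K):=\prod\nolimits_{\mathcal{U}}H^{j}_{c}(X,K_{\chi}) \]
are vector spaces over the corresponding ultrapower of $\Lambda$, which is a field. Corollary~\ref{dims} gives
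\[ \dim\omega^{j}(K)=\eu(\pH^{j}K). \]
Thus $\omega^{*}$ is a cohomological, symmetric monoidal functor to finite dimensional graded vector spaces, whose kernel consists of the negligible complexes.

It follows that the negligible complexes form an ideal, so that convolution descends to $\Db(X)$. It preserves the heart, since this consists of the objects with $\omega^{j}=0$ for $j\neq0$. Finally, $\omega:=\omega^{0}$ is an exact faithful tensor functor on $\Pb(X)$.

\subsection{Duals}

Put $K^{\vee}:=[-1]^{*}\VD K$. For a perverse sheaf $M$, the embedding $x\mapsto(-x,x)$ identifies the stalk of $M^{\vee}*M$ at $0$ with $R\Gamma_{c}(X,\VD M\otimes M)$. The trace map from this complex to $\Lambda$ is adjoint to a morphism
\[ \ev:M^{\vee}*M\longrightarrow\delta_{0}\quad\text{in }\DD(X). \]

\begin{lemma}\label{ev}
The pairing $\omega(\ev)$ is perfect. In particular $(-)^{\vee}$ preserves negligible complexes, and $\ev$ is invertible in $\Db(X)$ if $\eu(M)=1$.
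\end{lemma}

\begin{proof}
Let $\chi$ be good for $M\oplus M^{\vee}$. We have $(M^{\vee})_{\chi}\simeq[-1]^{*}\VD(M_{\chi})$. The K\"unneth isomorphism followed by restriction to the diagonal is the cup product. Hence $\ev$ induces the pairing
\[ H^{0}_{c}(X,\VD(M_{\chi}))\otimes H^{0}_{c}(X,M_{\chi})\longrightarrow\Lambda \]
given by cup product and trace. As $H^{0}_{c}(X,M_{\chi})\simeq H^{0}(X,M_{\chi})$, it is perfect by Verdier duality.
\end{proof}

\begin{theorem}
The category $\Pb(X)$ is Tannakian over $\Lambda$. An object $M$ has dimension $\eu(M)$ and dual $M^{\vee}$.
\end{theorem}

\begin{proof}
We have $\End(\delta_{0})=\Lambda$ by \ref{sssec:minimal}, so only rigidity is in question. We argue as in \cite[Prop.~1.20]{DM}. Let $r:=\eu(M)\geq1$. The object $\bigwedge^{r}M$ has Euler characteristic one, and is invertible by Lemma~\ref{ev}. Put
\[ M':=\textstyle\bigwedge^{r-1}M*\big(\bigwedge^{r}M\big)^{-1}. \]
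The product and coproduct of the exterior algebra give maps $M'*M\to\delta_{0}$ and $\delta_{0}\to M*M'$. After rescaling one of them, they satisfy the triangle identities once $\omega$ is applied. Since $\omega$ is faithful, $M$ is dualizable. Lemma~\ref{ev} then identifies its dual with $M^{\vee}$.
\end{proof}

\begin{definition}
For $M\in\Pb(X)$, let $\langle M\rangle$ be the smallest full subcategory that contains $M$ and $\delta_{0}$ and is stable under sums, convolution, duals and subquotients. The \emph{Tannaka group} $G(M)$ is the automorphism group of a fibre functor on $\langle M\rangle$ with values in $\Lambda$-vector spaces.
\end{definition}

Such a fibre functor exists because $\Lambda$ is algebraically closed \cite[Cor.~6.20]{De90}, and it is unique up to isomorphism. The object $M$ corresponds to a faithful representation of $G(M)$. If $M$ is simple, then $G(M)$ is reductive.

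\subsection{Forgetting supports}

\begin{lemma}\label{cone}
Let $M,N\in\Perv(X)$, and let $C$ be the cone of the natural map
\[ f:K:=m_{!}(M\boxtimes N)\longrightarrow K':=m_{*}(M\boxtimes N). \]
Then $C$ is negligible on $X$, and $i^{!}C$ is negligible on $T$.
\end{lemma}

\begin{proof}
Choose $\chi$ good for $M$, $N$, $K$, $C$ and $i_{*}i^{!}C$. We have $\pi\circ m=m_{A}\circ(\pi\times\pi)$, where the group law $m_{A}$ of $A$ is proper. By the K\"unneth formulas, the composite
\[ \pi_{!}K_{\chi}\longrightarrow\pi_{*}K_{\chi}\longrightarrow\pi_{*}K'_{\chi} \]
is obtained by applying $m_{A*}$ to
\[ \pi_{!}M_{\chi}\boxtimes\pi_{!}N_{\chi}\longrightarrow\pi_{*}M_{\chi}\boxtimes\pi_{*}N_{\chi}. \]
It is therefore invertible. So is its first arrow, and we conclude that $\pi_{*}C_{\chi}=0$.

In particular $R\Gamma(X,C_{\chi})=0$. By base change, $R\Gamma(X,(i_{*}i^{!}C)_{\chi})$ is the costalk of $\pi_{*}C_{\chi}$ at $0\in A$, and vanishes too. Now apply Corollary~\ref{dims}.
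\end{proof}

\section{Infinitesimal twists}\label{sec:twist}

\subsection{The derivation $\theta$}

Let $u:\Pi_{X}\to\ZZ_{\ell}$ be a linear form. It defines a class $[u]\in H^{1}(X,\Lambda)$, represented by an extension of local systems
\[ 0\to\Lambda\to L_{u}\to\Lambda\to0,\qquad \gamma\longmapsto\begin{pmatrix}1&u(\gamma)\\0&1\end{pmatrix}. \]

\begin{definition}
For $K\in\DD(X)$, we define $\theta_{u}(K):K\to K[1]$ to be the tensor product of $\id_{K}$ with $[u]:\Lambda\to\Lambda[1]$.
\end{definition}

This is the connecting map of the triangle $K\to K\otimes L_{u}\to K$. It is natural in $K$, so it descends to $\Db(X)$. The functor $-\otimes L_{u}$ preserves negligible complexes, and descends as well.

\begin{lemma}\label{leibniz}
For $K,K'\in\Db(X)$ we have\footnote{We identify $K[1]$ with $\delta_{0}[1]*K$, and use the symmetry constraint to move the factor $\delta_{0}[1]$ to the front. Our formulas never contain two such factors, so no signs arise.}
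\[ \theta_{u}(K*K')=\theta_{u}(K)*\id_{K'}+\id_{K}*\theta_{u}(K'). \]
\end{lemma}

\begin{proof}
By the projection formula, the left side is obtained by applying $m_{!}$ to $\id_{K\boxtimes K'}\otimes m^{*}[u]$. Since $m$ induces addition on Tate modules, we have $m^{*}[u]=\mathrm{pr}_{1}^{*}[u]+\mathrm{pr}_{2}^{*}[u]$.
\end{proof}

\subsubsection{Detecting supports}

\begin{lemma}\label{support}
Let $q:X\to Y$ be a homomorphism of semiabelian varieties, and let $M$ be a minimal perverse sheaf on $X$. Suppose that $\theta_{u}(M)=0$ in $\Db(X)$ for every $u$ pulled back from $\Pi_{Y}$. Then the support of $M$ has finite image in $Y$.
\end{lemma}

\begin{proof}
By hypothesis the projection $M\otimes L_{u}\to M$ has a section in $\Pb(X)$. Both sheaves are minimal, so it has a section in $\Perv(X)$.

Take an irreducible component of the support. It contains a smooth dense subset $Z$, open in the support, on which $M$ is a shift of a nonzero local system. Let $\rho$ be the corresponding representation of $\pi_{1}(Z)$. On $Z$ the section has the form $w\mapsto(Bw,w)$ for some endomorphism $B$, and its equivariance reads
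\[ u(\gamma)\cdot\id=B-\rho(\gamma)B\rho(\gamma)^{-1}\qquad(\gamma\in\pi_{1}(Z)). \]
Taking traces gives $u(\gamma)=0$. As this holds for all linear forms on $\Pi_{Y}$, the map $\pi_{1}(Z)\to\Pi_{Y}$ is zero. The coverings $[\ell^{a}]$ of $Y$ thus split over $Z$. In other words, $q|_{Z}$ is divisible by every power of $\ell$ in the group $\Mor(Z,Y)$.

We claim that $q|_{Z}$ is constant. If not, it is nonconstant on some smooth connected curve $S$ mapping to $Z$. Write $Y$ as an extension of an abelian variety $A_{Y}$ by a torus $T_{Y}$. There is an exact sequence
\[ 0\to\Mor(S,T_{Y})/T_{Y}(k)\to\Mor(S,Y)/Y(k)\to\Mor(S,A_{Y})/A_{Y}(k). \]
The left group is free of finite rank, because a unit on $S$ is determined up to a scalar by its divisor on the smooth compactification $\overline{S}$. The right group is $\Hom(\operatorname{Jac}\overline{S},A_{Y})$, which is also free of finite rank. Hence so is the middle group. It contains no nonzero element divisible by all powers of $\ell$, a contradiction.
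\end{proof}

\begin{corollary}\label{punctual}
If $M\in\Pb(X)$ satisfies $\theta_{u}(M)=0$ for all $u$, then $M$ is a direct sum of skyscrapers.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{support} to the minimal representative, with $q=\id$.
\end{proof}

\subsection{Component groups}

Recall that $\Gamma(M)$ is the group of torsion points $x\in X(k)$ with $\delta_{x}\in\langle M\rangle$.

\begin{theorem}\label{main}
Let $M$ be a perverse sheaf on a semiabelian variety $X$. Then $\Gamma(M)$ is finite, and $x\mapsto\delta_{x}$ induces an isomorphism
\[ G(M)/G(M)^{\circ}\simeq\Hom(\Gamma(M),\Lambda^{\times}). \]
\end{theorem}

We record some consequences before giving the proof.

\begin{corollary}\label{finite}
A minimal perverse sheaf has finite Tannaka group if and only if it is a direct sum of skyscrapers at torsion points. A finite group is the component group of some $G(M)$ if and only if it is isomorphic to a subgroup of $X(k)$.
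\end{corollary}

\begin{proof}
If $G(M)$ is finite, then all of its representations are sums of the characters $\delta_{x}$ with $x\in\Gamma(M)$, and we conclude by \ref{sssec:minimal}. Conversely, a sum of skyscrapers at points generating a finite group $\Gamma$ has Tannaka group $\Hom(\Gamma,\Lambda^{\times})$, which is abstractly isomorphic to $\Gamma$.
\end{proof}

\begin{remark}
If $k=\overline{\mathbf{F}}_{p}$ and $M$ is defined over a finite field, then $G(M)$ is the geometric Tannaka group of \cite{Ka12,FFK}. It is a subgroup of the arithmetic one. So a minimal sheaf with finite arithmetic Tannaka group is punctual as well.
\end{remark}

\begin{corollary}
Let $M$ be simple and non-negligible, with associated representation $V$. Then $\dim\End_{G(M)^{\circ}}(V)$ is the number of torsion points $x$ with $\delta_{x}*M\simeq M$. In particular, $V$ is irreducible under $G(M)^{\circ}$ if and only if $M$ is invariant under no nonzero torsion translation.
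\end{corollary}

\begin{proof}
The space $\End_{G(M)^{\circ}}(V)$ is a representation of the component group. The character $\delta_{x}$ occurs in it with multiplicity $\dim\Hom(\delta_{x}*M,M)$, which is $0$ or $1$. Any torsion point with $\delta_{x}*M\simeq M$ lies in $\Gamma(M)$, since then $\delta_{x}$ embeds in $M*M^{\vee}$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{main}}

Put $H:=G(M)/G(M)^{\circ}$, and regard $\Rep H$ as a full tensor subcategory of $\Pb(X)$. Let $R\in\Rep H$ be the algebra of functions on $H$, with product $\mu:R*R\to R$. We claim that $\theta_{u}(R)=0$ for all $u$.

Consider the morphism
\begin{align*}
\partial:\iHom(R,R)&\longrightarrow\iHom(R*R,R),\\
D&\longmapsto D\circ\mu-\mu\circ(D*\id+\id*D)
\end{align*}
of $\Rep H$. On underlying vector spaces, its kernel is the space of derivations of a finite product of copies of $\Lambda$. This is zero. Since $\Rep H$ is semisimple, $\partial$ is a split monomorphism.

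The object $R$ is dualizable, so these internal Homs are also internal Homs in $\Db(X)$. Applying $\Hom(\delta_{0},-[1])$ to $\partial$ thus gives an injection
\[ \Hom_{\Db(X)}(R,R[1])\hookrightarrow\Hom_{\Db(X)}(R*R,R[1]), \]
described by the same formula. By Lemma~\ref{leibniz}, it sends $\theta_{u}(R)$ to
\[ \theta_{u}(R)\circ\mu-\mu[1]\circ\theta_{u}(R*R). \]
This vanishes because $\theta_{u}$ is a natural transformation, and the claim follows.

By Corollary~\ref{punctual}, $R$ is a sum of skyscrapers. Every irreducible representation of $H$ occurs in $R$, and is therefore of the form $\delta_{x}$. Hence $H$ is abelian. The $\delta_{x}$ are pairwise non-isomorphic in $\Pb(X)$, so the character group of $H$ is identified with a finite subgroup of $X(k)$, contained in $\Gamma(M)$. Conversely, for $x\in\Gamma(M)$ the character $\delta_{x}$ has finite order, so it is trivial on $G(M)^{\circ}$. \qed

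\subsection{Objects of dimension one}

\begin{theorem}\label{rankone}
Let $M$ be a simple non-negligible perverse sheaf on $X$. If $\eu(M)=1$, or more generally if $G(M)^{\circ}$ is solvable, then $M$ is supported on a single coset of $T$.
\end{theorem}

\begin{corollary}
Every invertible object of $\Pb(X)$ has the form $\delta_{x}*i_{*}N$, with $x\in X(k)$ and $N$ an invertible object of $\Pb(T)$. On an abelian variety, the invertible objects are the skyscrapers.
\end{corollary}

\begin{proof}
An invertible object is represented by a simple perverse sheaf of Euler characteristic one. Translate its support into $T$, and use Lemma~\ref{ev} on $T$.
\end{proof}

\subsubsection{The logarithmic derivative}

Let $M$ be perverse with $\eu(M)=1$. Then $-*M$ is an autoequivalence of $\Db(X)$. For each linear form $v$ on $\Pi_{X}$ there is thus a unique morphism $\tau_{v}:\delta_{0}\to\delta_{0}[1]$ in $\Db(X)$ with
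\[ \theta_{v}(M)=\tau_{v}*\id_{M}. \]

\begin{lemma}\label{fromT}
The morphism $\tau_{v}$ lies in the image of $i_{*}:\Db(T)\to\Db(X)$.
\end{lemma}

\begin{proof}
Let $f:K\to K'$ be as in Lemma~\ref{cone}, with $N=M^{\vee}$. In $\DD(X)$ we have morphisms
\[ \ev:K\to\delta_{0},\qquad c:=\ev^{\vee}:\delta_{0}\to K'. \]
By Lemmas~\ref{ev} and \ref{cone}, all of $\ev$, $c$ and $f$ become invertible in $\Db(X)$. Hence $\ev\circ f^{-1}\circ c$ is a nonzero scalar $\lambda$. Define
\[ \phi:=\ev[1]\circ\big(\theta_{v}(M)*\id_{M^{\vee}}\big):K\longrightarrow\delta_{0}[1], \]
again a morphism of $\DD(X)$. In $\Db(X)$ we have $\phi=\tau_{v}\circ\ev$, and so
\[ \lambda\tau_{v}=\phi\circ f^{-1}\circ c. \]

As $\delta_{0}$ is supported on $T$, the map $c$ factors through $i_{*}i^{!}K'$. By Lemma~\ref{cone}, $i^{!}f$ is invertible in $\Db(T)$. Therefore $\lambda\tau_{v}$ is the composite
\[ \delta_{0}\longrightarrow i_{*}i^{!}K'\xleftarrow{\ \sim\ }i_{*}i^{!}K\longrightarrow\delta_{0}[1], \]
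where the last arrow is the counit followed by $\phi$. Each of the three arrows comes from $\DD(T)$, because $i_{*}:\DD(T)\to\DD(X)$ is fully faithful.
\end{proof}

\subsubsection{Proof of Theorem~\ref{rankone}: dimension one}

Suppose that $\eu(M)=1$. Fix a linear form $u$ pulled back from $\Pi_{A}$. By Lemma~\ref{support} applied to $\pi$, and the irreducibility of the support of $M$, it is enough to show that $\theta_{u}(M)=0$.

On $T\times X$ we have $m^{*}L_{u}\simeq\mathrm{pr}_{2}^{*}L_{u}$. The projection formula gives an isomorphism
\[ (i_{*}N*M)\otimes L_{u}\simeq i_{*}N*(M\otimes L_{u}), \]
natural in $N\in\DD(T)$ and hence in $N\in\Db(T)$. Let $v$ be any linear form on $\Pi_{X}$. By Lemma~\ref{fromT} we may apply this naturality to $\tau_{v}$, and we find
\begin{equation}\label{eq:second}
\theta_{v}(M\otimes L_{u})=\theta_{v}(M)\otimes\id_{L_{u}}=\tau_{v}*\id_{M\otimes L_{u}}.
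\end{equation}

Now put $E:=(M\otimes L_{u})*M^{\vee}\in\Pb(X)$, so that $E*M\simeq M\otimes L_{u}$. Both $\theta_{v}$ and $\tau_{v}*\id$ are natural transformations, so \eqref{eq:second} says that
\[ \theta_{v}(E*M)=\tau_{v}*\id_{E*M}. \]
On the other hand, Lemma~\ref{leibniz} gives
\[ \theta_{v}(E*M)=\theta_{v}(E)*\id_{M}+\tau_{v}*\id_{E*M}. \]
Since $M$ is invertible, $\theta_{v}(E)=0$. This holds for all $v$, so $E$ is a sum of skyscrapers by Corollary~\ref{punctual}. In particular $E$ is semisimple in $\Pb(X)$, and hence so is $M\otimes L_{u}\simeq E*M$. The extension $0\to M\to M\otimes L_{u}\to M\to0$ therefore splits, that is, $\theta_{u}(M)=0$. \qed

\subsubsection{Proof of Theorem~\ref{rankone}: the general case}

The group $G(M)$ is reductive, so the hypothesis means that $G(M)^{\circ}$ is a torus. Let $n\geq1$ annihilate $\Gamma(M)$. The functor $[n]_{*}$ is $t$-exact and symmetric monoidal, and it preserves Euler characteristics. It thus induces an embedding
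\[ G([n]_{*}M)\hookrightarrow G(M). \]
It sends $\delta_{x}$ to $\delta_{0}$ for $x\in\Gamma(M)$. By Theorem~\ref{main}, the image of the embedding lies in the torus $G(M)^{\circ}$. Hence $[n]_{*}M$ has a simple constituent $N$ with $\eu(N)=1$, and we have just shown that $N$ is supported on a coset of $T$.

The isogeny $[n]$ is the composite of a purely inseparable isogeny and an \'etale one, so $[n]^{*}$ is $t$-exact. Thus $[n]^{*}N$ is a nonzero subquotient of
\[ [n]^{*}[n]_{*}M\simeq\bigoplus_{x\in X[n](k)}\delta_{x}*M. \]
Some translate of $M$ is then a constituent of $[n]^{*}N$, whose support has finite image in $A$. As the support of $M$ is irreducible, it lies in one coset of $T$. \qed

\section{Big monodromy}

In this section $M$ is a simple perverse sheaf on $X$ with $\eu(M)\geq2$, and $V$ is the corresponding representation of $G(M)$.

\subsection{Larsen's alternative}

\begin{corollary}\label{larsen}
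If $\mathfrak{sl}(V)$ is an irreducible representation of $G(M)$, then $G(M)$ contains $SL(V)$.
\end{corollary}

\begin{proof}
The Lie algebra of $G(M)$ is a subrepresentation of $\mathfrak{sl}(V)\oplus\Lambda$. It either contains $\mathfrak{sl}(V)$ or consists of scalars. In the second case $\mathfrak{sl}(V)$ is an irreducible representation of the component group, of dimension at least $3$. This is impossible, since that group is abelian by Theorem~\ref{main}.
\end{proof}

\subsection{Sidon sets}

\begin{definition}
A closed subvariety $Z\subset X$ is a \emph{Sidon set} if, for $z_{1},\dots,z_{4}\in Z(k)$, the equation $z_{1}+z_{2}=z_{3}+z_{4}$ implies $z_{1}\in\{z_{3},z_{4}\}$.
\end{definition}

\begin{theorem}\label{sidon}
If the support of $M$ is a Sidon set, then $G(M)$ contains $SL(V)$.
\end{theorem}

\begin{proof}
Let $Z$ be the support. It is irreducible, and has positive dimension because $\eu(M)\geq2$. Write $d(x,y):=x-y$, and let $P$ be the image of
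\[ \pH^{0}d_{!}(M\boxtimes\VD M)\longrightarrow\pH^{0}d_{*}(M\boxtimes\VD M). \]
By Lemma~\ref{cone}, $P$ represents $M*M^{\vee}$ in $\Pb(X)$. We claim that its restriction to $W:=X\setminus\{0\}$ is simple.

Let $Y$ be the complement of the diagonal in $Z\times Z$, and let $N$ be the restriction of $M\boxtimes\VD M$ to $Y$, a simple perverse sheaf. The Sidon property says that $d:Y\to W$ is injective. By Zariski's main theorem it factors as a dense open immersion $j:Y\to\overline{Y}$ followed by a finite map $\nu:\overline{Y}\to W$. Since $\nu_{*}$ is $t$-exact, we have
\[ P|_{W}\simeq\nu_{*}j_{!*}N. \]
Put $W':=W\setminus\nu(\overline{Y}\setminus Y)$. Its preimage in $\overline{Y}$ is nonempty for dimension reasons, and is contained in $Y$. Over $W'$ the map $\nu$ is finite and injective, hence a universal homeomorphism onto a closed subvariety. So $P|_{W'}$ is simple. Finite direct images commute with intermediate extension, so $P|_{W}$ is the intermediate extension of $P|_{W'}$. This proves the claim.

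All the composition factors of $P$ but one are thus isomorphic to $\delta_{0}$. Hence $\End(V)$ has at most one nontrivial composition factor. The representation $\mathfrak{sl}(V)$ is nonzero and semisimple, and it has no invariants by Schur's lemma. It is therefore irreducible, and Corollary~\ref{larsen} applies.
\end{proof}

\subsection{Example: Dirichlet twists}

Let $a_{1},\dots,a_{d}\in k$ be distinct, with $d\geq2$, and consider the closed embedding
\[ \mathbf{A}^{1}\setminus\{a_{1},\dots,a_{d}\}\longrightarrow\GM^{d},\qquad x\longmapsto(x-a_{1},\dots,x-a_{d}). \]
Its image is a Sidon set, because two monic quadratic polynomials that agree at $a_{1}$ and $a_{2}$ are equal.

Let $\mathcal{F}$ be any irreducible local system on a dense open subset of this curve, with arbitrary ramification, and let $M$ be the intermediate extension of $\mathcal{F}[1]$. If $r:=\eu(M)\geq2$, then Theorem~\ref{sidon} gives
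\[ SL_{r}\subset G(M)\subset GL_{r}. \]
Over a finite field, $G(M)$ is the geometric monodromy group of the family of twists of $\mathcal{F}$ by Dirichlet characters modulo $\prod_{j}(x-a_{j})$.

\begin{thebibliography}{SFFK}

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[De77]{De77} P.~Deligne, \emph{Th\'eor\`emes de finitude en cohomologie $\ell$-adique}, with an appendix by L.~Illusie, in SGA~$4\frac12$, Lecture Notes in Math. 569 (1977).

\bibitem[De90]{De90} P.~Deligne, \emph{Cat\'egories tannakiennes}, in The Grothendieck Festschrift II, Progr. Math. 87 (1990).

\bibitem[DM]{DM} P.~Deligne, J.~S.~Milne, \emph{Tannakian categories}, in Lecture Notes in Math. 900 (1982).

\bibitem[EK]{EK} H.~Esnault, M.~Kerz, \emph{\'Etale cohomology of rank one $\ell$-adic local systems in positive characteristic}, Selecta Math. 27 (2021).

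\bibitem[FFK]{FFK} A.~Forey, J.~Fres\'an, E.~Kowalski, \emph{Arithmetic Fourier transforms over finite fields: generic vanishing, convolution, and equidistribution}, arXiv:2109.11961.

\bibitem[FFK2]{FFK2} A.~Forey, J.~Fres\'an, E.~Kowalski, \emph{Sidon sets in algebraic geometry}, Int. Math. Res. Not. (2024).

\bibitem[GL]{GL} O.~Gabber, F.~Loeser, \emph{Faisceaux pervers $\ell$-adiques sur un tore}, Duke Math. J. 83 (1996).

\bibitem[GT]{GT} R.~Guralnick, P.~H.~Tiep, \emph{Decompositions of small tensor powers and Larsen's conjecture}, Represent. Theory 9 (2005).

\bibitem[Jo]{Jo} J.-P.~Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progr. Math. 42 (1983).

\bibitem[Ka04]{Ka04} N.~Katz, \emph{Larsen's alternative, moments, and the monodromy of Lefschetz pencils}, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press (2004).

\bibitem[Ka12]{Ka12} N.~Katz, \emph{Convolution and equidistribution: Sato--Tate theorems for finite-field Mellin transforms}, Ann. of Math. Stud. 180 (2012).

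\bibitem[Kr14]{Kr14} T.~Kr\"amer, \emph{Perverse sheaves on semiabelian varieties}, Rend. Semin. Mat. Univ. Padova 132 (2014).

\bibitem[Kr22]{Kr22} T.~Kr\"amer, \emph{Characteristic cycles and the microlocal geometry of the Gauss map, I}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem[KW]{KW} T.~Kr\"amer, R.~Weissauer, \emph{Vanishing theorems for constructible sheaves on abelian varieties}, J. Algebraic Geom. 24 (2015).

\bibitem[Po]{Po} C.~Podelski, \emph{Tannaka groups of holonomic $\mathcal{D}$-modules on semi-abelian varieties are almost connected}, arXiv:2611.22919.

\bibitem[SFFK]{SFFK} W.~Sawin, A.~Forey, J.~Fres\'an, E.~Kowalski, \emph{Quantitative sheaf theory}, J. Amer. Math. Soc. 36 (2023).

\bibitem[We12]{We12} R.~Weissauer, \emph{Why certain Tannaka groups attached to abelian varieties are almost connected}, arXiv:1207.4039.

\bibitem[We16]{We16} R.~Weissauer, \emph{Vanishing theorems for constructible sheaves on abelian varieties over finite fields}, Math. Ann. 365 (2016).

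\bibitem[Zu]{Zu} B.~Zurbuchen, \emph{Equidistribution and convolution: arithmetic fiber functors}, arXiv:2602.21878.

\end{thebibliography}

\end{document}
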